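\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\usepackage[utf8]{inputenc}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\m}{\mathfrak m_N}
\newcommand{\q}{\mathfrak q}
\newcommand{\cc}{\mathfrak c}
\newcommand{\dd}{\mathrm d}
\newcommand{\na}{\nabla}
\newcommand{\bx}{\mathbf x}
\newcommand{\bv}{\mathbf v}
\newcommand{\bX}{\mathbf X}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\Var}{\operatorname{Var}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assu}{Assumption}

\title{The Eyring--Kramers law for mean-field\\ kinetic Langevin samplers}
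\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A system of $N$ interacting Langevin particles, kinetic or overdamped, is studied when the free energy has several local minimizers, so that no log-Sobolev inequality holds uniformly in $N$. The Eyring--Kramers law is established as $N\to\infty$, at fixed temperature and for interactions of any strength. The generator has exactly one small eigenvalue per local minimizer, and the rest of its spectrum stays away from zero uniformly in $N$. All the small eigenvalues are computed up to a factor $1+o(1)$. The transition time out of a metastable phase is asymptotically exponential, with a rate known to the same precision. The prefactors consist of Fredholm determinants and of the unstable eigenvalue of the linearized Vlasov--Fokker--Planck equation. The only condition on the shape of the landscape is that its critical points are non-degenerate.
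\end{abstract}

\section{Overview}

Let $\X$ be $\R^d$ or the torus $\T^d$. An energy $F:\mathcal P_2(\X)\to\R$ defines the free energy
\[\cF(\mu)=F(\mu)+\int\mu\ln\mu\,,\]
whose critical points are the solutions of
\begin{equation}\label{eq:sc}
\mu\propto e^{-U_\mu}\,,\qquad U_\mu=\frac{\delta F}{\delta m}(\mu,\cdot)\,.
\end{equation}
To approximate a global minimizer $\bar\mu_*$, one usually runs a Langevin dynamics for the Gibbs measure
\[\mu_\infty^N\propto e^{-U_N}\,,\qquad U_N(\bx)=NF(\pi_\bx)\,,\qquad \pi_\bx=\frac1N\sum_{i=1}^N\delta_{x_i}\,.\]
Monmarché and Schuh \cite{MS} bound the error of a second-order kinetic scheme of this type under a log-Sobolev inequality (LSI), possibly defective, which is uniform in $N$. As they observe \cite[Lemma 2]{MS}, this assumption forces every solution of \eqref{eq:sc} to be a global minimizer. It therefore rules out metastable phases, and already fails for the double-well Curie--Weiss model below its critical temperature.

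Our aim is to find the convergence time of the particle system in this remaining regime. In the simplest case, a local minimizer $\mu_a$ is separated from the lower ones by a single saddle $\mu_s$. We show that the particles leave $\mu_a$ after an asymptotically exponential time of rate
\begin{equation}\label{eq:EK}
\frac{\omega_s}{2\pi}\sqrt{\frac{\det A_a}{|\det A_s|}}\;e^{-N(\cF(\mu_s)-\cF(\mu_a))}\,.
\end{equation}
Here $A_a$ and $A_s$ are the Hessians of $\cF$, and $\omega_s$ is the growth rate of the instability of the non-linear equation at $\mu_s$. Our main results are Theorem~\ref{thm:spec}, on the spectrum, and Theorem~\ref{thm:time}, on transition times. They allow any number of wells, with wells and saddles possibly at equal levels.

Formula \eqref{eq:EK} is what one would guess by treating the empirical measure as a diffusion at temperature $1/N$. The small-noise theory does not apply, however. Each particle feels a noise of order one, the dimension grows with $N$, the barrier is partly entropic, and finite-dimensional order parameters are in general not Markovian. To our knowledge, for general interacting diffusions only estimates on the exponential scale were available \cite{DG,GS,Mexit}. Prefactors were known for overdamped models whose barycenter is an autonomous diffusion \cite{Mtoy}, and for the overdamped Curie--Weiss model when the temperature is also sent to zero \cite{BM}.

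The proof has three steps. First, we penalize finitely many moments to make the free energy convex, which gives a gap, uniform in $N$, above the first few eigenvalues. Second, a dimension-free hypocoercive estimate transfers this gap to the kinetic process. Third, we build trial functions from the unstable mode of the linearized equation. This mode is a function on the one-particle phase space, so the prefactor keeps track of the microscopic dynamics.

\medskip
Section~\ref{sec:set} gives the assumptions and results. Section~\ref{sec:disc} comments on them and on the literature, and Section~\ref{sec:ex} contains examples. The theorems are proved in Section~\ref{sec:proofs} from two propositions, established in Section~\ref{sec:key}. A Laplace-type lemma is proved in Appendix~\ref{app}.

\section{Settings and results}\label{sec:set}

\subsection{The process}

For a fixed friction $\gamma>0$, the kinetic process $\bZ=(\bX,\mathbf V)$ solves
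\[\dd\bX_t=\mathbf V_t\,\dd t\,,\qquad \dd\mathbf V_t=-\na U_N(\bX_t)\dd t-\gamma\mathbf V_t\,\dd t+\sqrt{2\gamma}\,\dd\mathbf B_t\,.\]
This is the limit of the chain of \cite{MS} as the step size vanishes. Its generator is $\cL=T+\gamma S$, with
\[T=\bv\cdot\na_\bx-\na U_N\cdot\na_\bv\,,\qquad S=\Delta_\bv-\bv\cdot\na_\bv\,,\]
and its carré du champ is $\Gamma f=\gamma|\na_\bv f|^2$. We work with the \emph{unnormalized} invariant measure $\m=e^{-U_N}\dd\bx\otimes\mathcal N(0,I_{dN})$, and write $\nu_\infty^N$ for its normalization. For functions of $N$ particles, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\m)$, and $\cE(f)=\int\Gamma f\,\dd\m$. If $\mu$ is a law on $\X$, possibly with an index, then $\nu=\mu\otimes\mathcal N(0,I_d)$ carries the same index. We abbreviate $\pi(g)=\frac1N\sum_ig(z_i)$, where $z_i=(x_i,v_i)$.

The overdamped process, with generator $\cL_o=\Delta-\na U_N\cdot\na$, is treated at the same time. In that case there are no velocities, $\cL=\cL_o$, $\nu=\mu$ and $\Gamma f=|\na_\bx f|^2$. \emph{All the results below hold for both processes.}

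For smooth potentials, $\mathcal C_c^\infty$ is a core for these generators and their adjoints; see \cite[Section 5.2]{HN} for the kinetic case. The letters $c,C$ denote positive constants independent of $N$.

\subsection{General assumptions}

\begin{assu}\label{as:F}
The energy is of the form
\[F(\mu)=\mu(V)+\frac\kappa2\left(\mu(|x|^2)-|\mu(x)|^2\right)+\Phi(\mu(\phi))\,,\]
where $\mathbb H$ is a separable Hilbert space and $V:\X\to\R$, $\phi:\X\to\mathbb H$, $\Phi:\mathbb H\to\R$ are $\mathcal C^\infty$. The maps $\phi,\na\phi,\na^2\phi,\na^2\Phi$ are bounded, and $\na^2\Phi\geqslant-\mathsf C$ for a compact operator $\mathsf C\geqslant0$.

If $\X=\T^d$, then $\kappa=0$. If $\X=\R^d$, then $\kappa\geqslant0$, $V$ is the sum of a strongly convex function and a bounded one, $\na^2V$ is bounded below, and $\na V$ has polynomial growth.
\end{assu}

No smallness is required, and every smooth pair interaction on the torus is covered (Section~\ref{sec:ex}). Set
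\[\hat V=V+\tfrac\kappa2|x|^2,\qquad \hat\phi=(x,\phi),\qquad \hat\Phi(m_1,m_2)=\Phi(m_2)-\tfrac\kappa2|m_1|^2,\]
dropping the first component on the torus. Then $F(\mu)=\mu(\hat V)+\hat\Phi(\mu(\hat\phi))$.

The Hessian of the free energy at $\mu$ is the self-adjoint operator $A=I+K$ on the space $L^2_0(\nu)$ of centered functions, where
\[\nu(hKh)=\na^2\hat\Phi(\mu(\hat\phi))\big[\nu(h\hat\phi),\nu(h\hat\phi)\big]\,.\]
In other words, $K$ is the integral operator whose kernel is $\frac{\delta^2F}{\delta m^2}(\mu,\cdot,\cdot)$, centered in both variables. It is of trace class, since $h\mapsto\nu(h\hat\phi)$ is Hilbert--Schmidt. So the Fredholm determinant $\det A$ is defined. The number of negative eigenvalues of $A$ is called the index of $\mu$. Neither quantity depends on the presence of velocities.

\begin{assu}\label{as:Morse}
At every solution of \eqref{eq:sc}, the operator $A$ is invertible.
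\end{assu}

Equip $\mathcal P_2(\X)$ with the distance $\mathcal W_1$. A \emph{valley} of level $\sigma$ is a path component of $\{\cF<\sigma\}$. A critical point $\mu$ is a \emph{separating saddle} if it lies in the closure of two distinct valleys of level $\cF(\mu)$.

\begin{lem}\label{lem:land}
Under Assumptions~\ref{as:F} and \ref{as:Morse}, there are finitely many critical points. The local minimizers are those of index $0$, and every valley contains one. A separating saddle has index $1$ and lies in the closure of exactly two valleys of its level.
\end{lem}

Denote the local minimizers by $(\mu_a)_{a\in\cM}$ and the separating saddles by $(\mu_s)_{s\in\cS}$. Write $n=|\cM|$ and $\cF_a=\cF(\mu_a)$, and similarly $\cF_s,A_a,A_s$. Let $L_s$ be the generator of a single Langevin particle, kinetic or overdamped, in the frozen potential $U_{\mu_s}$.

\begin{lem}\label{lem:omega}
For each $s\in\cS$ there is a unique $\omega_s>0$ such that $A_sL_s\psi_s=\omega_s\psi_s$ for some non-zero $\psi_s\in D(L_s)\cap L^2_0(\nu_s)$.
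\end{lem}

The adjoint $L_s^*A_s$ is the linearization at $\nu_s$ of the Vlasov--Fokker--Planck equation, or of the McKean--Vlasov equation in the overdamped case. Thus $\omega_s$ is its unstable eigenvalue.

\subsection{Main results}

For $a\in\cM$ and $s\in\cS$, define
\[p_a=\frac{e^{-N\cF_a}}{\sqrt{\det A_a}}\,,\qquad \cc_s=\frac{\omega_s}{2\pi}\,\frac{e^{-N\cF_s}}{\sqrt{|\det A_s|}}\,.\]
For each $s\in\cS$, choose arbitrarily $s^-,s^+\in\cM$, one in each of the two valleys adjacent to $\mu_s$. For $g:\cM\to\R$, set
\[|g|_N^2=\sum_{a\in\cM}p_a\,g(a)^2\,,\qquad \cD(g)=\sum_{s\in\cS}\cc_s\big(g(s^+)-g(s^-)\big)^2\,.\]
Let $Q$ be the generator of the associated reversible chain on $\cM$, which jumps from $s^\pm$ to $s^\mp$ at rate $\cc_s/p_{s^\pm}$. Denote by $0=\lambda_1^Q<\lambda_2^Q\leqslant\dots\leqslant\lambda_n^Q$ the eigenvalues of $-Q$.

\begin{thm}\label{thm:spec}
Under Assumptions~\ref{as:F} and \ref{as:Morse}, there are $c,C>0$ such that the following holds for $N$ large. The spectrum of $-\cL$ in $\{\operatorname{Re}z<c\}$ consists of exactly $n$ eigenvalues, counted with multiplicity. They are real and, in increasing order, satisfy
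\[\lambda_j=(1+o(1))\,\lambda_j^Q\,,\qquad 1\leqslant j\leqslant n\,.\]
The corresponding spectral projection $\Pi$ satisfies $\|e^{t\cL}(I-\Pi)\|\leqslant Ce^{-ct}$ for all $t\geqslant0$. If $n\geqslant2$, then
\[e^{-\lambda_2t}\leqslant\|e^{t\cL}-\nu_\infty^N\|\leqslant Ce^{-\lambda_2t}\,.\]
\end{thm}

We turn to trajectories. Fix $a\in\cM$ such that $\cM_a=\{b\in\cM\setminus\{a\}:\cF_b\leqslant\cF_a\}$ is not empty. Define
\[k_a=\frac1{p_a}\min\big\{\cD(g):g(a)=1,\ g=0\text{ on }\cM_a\big\}\,.\]
The minimum is the effective conductance between $a$ and $\cM_a$ in a finite electrical network. Let
\[\mathcal T_a=\{\mu\neq\mu_a:\cF(\mu)\leqslant\cF_a\}\,,\qquad \tau=\inf\{t\geqslant0:\mathcal W_1(\pi_{\bX_t},\mathcal T_a)\leqslant\varepsilon\}\,.\]

\begin{thm}\label{thm:time}
Under Assumptions~\ref{as:F} and \ref{as:Morse}, let $\bZ_0\sim\nu_a^{\otimes N}$, and let $\varepsilon>0$ be fixed and small enough. Then $k_a\tau$ converges in law, as $N\to\infty$, to an exponential variable of mean $1$.
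\end{thm}

This gives a lower bound on the quadratic risk, the quantity that \cite{MS} bounds from above under a uniform LSI.

\begin{cor}\label{cor:risk}
In the setting of Theorem~\ref{thm:time}, for every $t\geqslant0$ and every bounded measurable $f$ on $\X$,
\[\liminf_{N\to\infty}\E\Big[\big(\pi_{\bX_{t/k_a}}(f)-\bar\mu_*(f)\big)^2\Big]\geqslant e^{-t}\big(\mu_a(f)-\bar\mu_*(f)\big)^2\,.\]
\end{cor}

\section{Discussion}\label{sec:disc}

\subsection{Scope of the results}

\paragraph{Distinct levels.} Suppose that the $\cF_a$ are pairwise distinct, and the $\cF_s$ as well. For each non-global minimizer $a$, there is then a unique $s\in\cS$ at the level of the lowest pass from $\mu_a$ to a lower minimizer. In this case $k_a\sim\cc_s/p_a$, which is \eqref{eq:EK}. Moreover, $\lambda_2,\dots,\lambda_n$ are equivalent to these $n-1$ rates, arranged in increasing order. Indeed, $|\cdot|_N^2$ and $\cD$ are then asymptotically diagonal in the basis of Lemma~\ref{lem:basis}.

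\paragraph{Inertia.} The choice of dynamics enters only through the numbers $\omega_s$. For any fixed friction, the kinetic and overdamped relaxation times therefore differ by a bounded factor. When $n=1$, both processes relax in $L^2$ uniformly in $N$. This holds even if unstable critical points exist and prevent a uniform LSI.

\paragraph{Non-degeneracy.} Assumption~\ref{as:Morse} is generic. With the notation of Section~\ref{sec:red}, replacing $V$ by $V-\xi\cdot\theta$ turns $G(y)$ into $G(y+\xi)-\xi\cdot y-|\xi|^2/2$. By Sard's theorem and Lemma~\ref{lem:G}, the assumption then holds for almost every $\xi$.

\paragraph{What is not covered.} Assumption~\ref{as:Morse} excludes bifurcation points and continuous families of equilibria, such as those created by translation invariance. Theorem~\ref{thm:time} gives convergence in law, and we do not prove convergence of the mean. Finally, the results are asymptotic in $N$ and concern continuous time. We do not quantify the effect of the step size on \eqref{eq:EK}.

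\subsection{Related works}

\paragraph{Convergence uniformly in $N$.} Uniform functional inequalities are proved in \cite{GLWZ} for weak interactions, in \cite{Wang,MLSI} for flat-convex energies and their perturbations, and in \cite{BBD} under a criterion on the free energy. Their relation with non-linear inequalities is studied in \cite{MPL}, and their use for sampling in \cite{Kook,MS}. Section~\ref{sec:gap} combines the Bochner argument of \cite{GLWZ,Wang,MLSI} with an auxiliary Gaussian field, as in \cite{BBD}. The difference is that here the law of the field has several wells.

\paragraph{Metastability of mean-field systems.} Dawson and Gärtner \cite{DG} related the free energy to dynamical large deviations, and Gvalani and Schlichting \cite{GS} proved a mountain pass theorem for it. Local convergence of the non-linear flow is the subject of \cite{MR}, and exponentially long exit times are obtained in \cite{Mexit}. The closest works are \cite{BM,Mtoy}, described in the overview. For discrete spins, sharp asymptotics have been obtained by potential theory \cite{BBI}. Fredholm determinants are classical in the static Laplace method \cite{Bol,BAB}.

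\paragraph{Small-noise diffusions.} In fixed dimension, the Eyring--Kramers law is proved in \cite{BEGK,HKN} for reversible diffusions and in \cite{HHS,BLPM} for kinetic ones. See \cite{BG} for stochastic PDEs. We borrow the error-function quasimodes of \cite{BEGK,LPM,BLPM}, and the use of velocity reversal to make the low spectrum self-adjoint from \cite{HHS}. The hypocoercive norm is that of \cite{DMS}. The proof of Theorem~\ref{thm:time} is in the spirit of the resolvent approach \cite{LMS}.

\section{Examples}\label{sec:ex}

\subsection{Pair interactions}

Let $F(\mu)=\mu(V)+\frac12\iint W\dd\mu\,\dd\mu$ on the torus, with $V,W$ smooth and $W$ symmetric. Expand $W=\sum W_{jk}\,e_j\otimes e_k$ in the real Fourier basis, and set $w_k=\sup_j|W_{jk}|^{1/4}$. This sequence decays faster than any power, so $\phi=(w_ke_k)_k$ is smooth with values in $\ell^2$. Take for $2\Phi$ the quadratic form with entries $W_{jk}/(w_jw_k)$, where $0/0=0$. These entries are bounded by $w_jw_k$, so the form is compact and Assumption~\ref{as:F} holds.

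On $\R^d$, the non-convex example of \cite[Section 4.2]{MS} has $W(x,x')=Le^{-|x-x'|^2}+s|x-x'|^2$, and is treated there for small $s$. For $V$ as in Assumption~\ref{as:F}, that assumption holds for all $L,s>0$. It suffices to take $\kappa=2s$, $\phi$ the feature map of the Gaussian kernel, and $\Phi=\frac L2|\cdot|^2$.

\subsection{The double-well Curie--Weiss model}

Take $\X=\R$, $V(x)=\beta(x^4/4-x^2/2)$ with $\beta>0$, and $\Phi=0$. Let $\mu_{(m)}\propto e^{-\hat V+\kappa mx}$, and denote its variance by $v_m$. By \cite{Daw}, a phase transition occurs when $\kappa v_0>1$. The critical points are then $\mu_{(0)}$ and $\mu_{(\pm m_*)}$, with $\kappa v_{m_*}<1$. Since $\det A=1-\kappa v_m$, Assumption~\ref{as:Morse} holds. The rate of transition between the two phases is
\[k=\frac\omega{2\pi}\sqrt{\frac{1-\kappa v_{m_*}}{\kappa v_0-1}}\;e^{-N(\cF(\mu_{(0)})-\cF(\mu_{(m_*)}))}\,,\]
and $\lambda_2\sim2k$. This holds throughout the low-temperature phase. By \eqref{eq:disp} below, $\omega$ is the positive solution of
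\[\omega\int_0^\infty e^{-\omega t}\,\E[X_0X_t]\,\dd t=v_0-\frac1\kappa\,,\]
where $X$ is one stationary Langevin particle in the potential $\hat V$. The prefactor thus depends on the whole autocorrelation function of a particle, as in the physical theory of Grote and Hynes \cite{GH}.

\section{Proofs of the main results}\label{sec:proofs}

\subsection{A finite-dimensional landscape}\label{sec:red}

Let $\Lambda=\|\mathsf C\|$ and fix $\varepsilon_0>0$ with $16\varepsilon_0\|\phi\|_\infty^2\leqslant1$. One more smallness condition on $\varepsilon_0$ will appear in Section~\ref{sec:gap}. Choose a non-zero orthogonal projection $P$ of finite rank with $\mathsf C\leqslant\Lambda P+\varepsilon_0$, and set
\[\theta=(\theta_1,\theta_2)=(\sqrt\kappa\,x,\sqrt\Lambda\,P\phi)\in\R^r\,,\qquad u=\pi(\theta)\,.\]
For $y=(y_1,y_2)\in\R^r$, define
\[\cF^y(\mu)=\cF(\mu)+\frac12|y-\mu(\theta)|^2\,,\qquad G(y)=\inf_\mu\cF^y(\mu)\,.\]
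The energy part of $\cF^y$ is $\mu(\hat V-y\cdot\theta)+\Phi_c(\mu(\phi))+|y|^2/2$, where $\Phi_c=\Phi+\frac\Lambda2|P\cdot|^2$ satisfies $\na^2\Phi_c\geqslant-\varepsilon_0$. Given $\mu$, let $\Theta:\R^r\to L^2_0(\nu)$ be the map $e\mapsto e\cdot(\theta-\mu(\theta))$.

\begin{lem}\label{lem:G}
Under Assumption~\ref{as:F}:
\begin{enumerate}
\item[(i)] $\cF^y$ is convex and has a unique minimizer $\mu^y$, which is continuous in $y$. The function $G$ is smooth, $G(y)\geqslant c|y|^2-C$, $\na^2G\leqslant I$, and $|\na G|\to\infty$ at infinity.
\item[(ii)] The map $\mu\mapsto\mu(\theta)$ is a bijection between the critical points of $\cF$ and those of $G$. It preserves the value, the index and non-degeneracy. At a non-degenerate critical point,
\begin{equation}\label{eq:wood}
(\na^2G)^{-1}=I+\Theta^*A^{-1}\Theta\,.
\end{equation}
\item[(iii)] The same map induces a bijection between the valleys of level $\sigma$ and the components of $\{G<\sigma\}$. This bijection preserves adjacency to critical points.
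\end{enumerate}
\end{lem}

\begin{proof}
(i) By Pinsker's inequality the entropy is $1$-strongly convex in $L^1$. Since $\varepsilon_0\|\phi\|_\infty^2<1$, the functional $\cF^y$ is strictly convex. It is also lower semi-continuous with tight sublevel sets. Its minimizer is the only solution of
\[\mu\propto\exp\big(-\hat V+y\cdot\theta-\na\Phi_c(\mu(\phi))\cdot\phi\big)\,.\]
The Hessian of $\cF^y$ is $A+\Theta\Theta^*\geqslant\frac12$. The implicit function theorem, applied to the equation for $\mu^y(\phi)$ in $\mathbb H$, gives smoothness in $y$ and
\[\na G(y)=y-\mu^y(\theta)\,,\qquad\na^2G=I-\Theta^*(A+\Theta\Theta^*)^{-1}\Theta\,.\]
The lower bound on $G$ follows from $\cF(\mu)\geqslant c|\mu(\theta)|^2-C$.

Since $\theta_2$ is bounded, $\na_{y_2}G=y_2+O(1)$. On $\R^d$, let $c_0>0$ be the convexity constant of the convex part of $V$. For $y_2$ in a bounded set, $\mu^y$ is a bounded perturbation of a strongly log-concave law, so its mean is within $O(1)$ of the mode of that law. Hence $|\mu^y(\theta_1)|\leqslant\frac\kappa{\kappa+c_0}|y_1|+C$, and $|\na G|\to\infty$ follows.

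(ii) A measure $\mu$ solves \eqref{eq:sc} if and only if $\mu=\mu^y$ with $y=\mu(\theta)$. This gives the bijection and the equality of values. The operators $A$ and $\na^2G$ are the two Schur complements of
\[\begin{pmatrix}A+\Theta\Theta^*&\Theta\\ \Theta^*&I\end{pmatrix},\]
whose diagonal blocks are positive definite. So they have the same index and nullity, and \eqref{eq:wood} is the block inversion formula.

(iii) We have $G(\mu(\theta))\leqslant\cF(\mu)$ and $\cF(\mu^y)\leqslant G(y)$. By convexity of $\cF^{\mu(\theta)}$, the free energy is at most $\cF(\mu)$ on the segment from $\mu$ to $\mu^{\mu(\theta)}$. Likewise, $G\leqslant G(y)$ on the segment from $y$ to $\mu^y(\theta)$. The continuous maps $\mu\mapsto\mu(\theta)$ and $y\mapsto\mu^y$ therefore induce mutually inverse maps on components. They also exchange the critical points, which gives the last claim.
\end{proof}

From now on Assumption~\ref{as:Morse} holds, so $G$ is a coercive Morse function with finitely many critical points. Write $y_a=\mu_a(\theta)$ and $y_s=\mu_s(\theta)$. By the Morse lemma, $\{G\leqslant\sigma\}$ is the union of the closures of the finitely many components of $\{G<\sigma\}$ and of isolated local minima. Two such closures can meet only at critical points of index $1$, near which $\{G<\sigma\}$ has two local components. Together with Lemma~\ref{lem:G} and the two inequalities that open the proof of (iii), this proves Lemma~\ref{lem:land}.

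The function $G$ also controls the Gibbs measure. The equation for $\mu^y$ gives
\begin{equation}\label{eq:tilt}
e^{-N|u-y|^2/2}\,\m=e^{-NG(y)}\,e^{-NB^y}\,(\nu^y)^{\otimes N}\,,
\end{equation}
where $B^y$ is the remainder of the first-order Taylor expansion of $\Phi_c(\pi(\phi))$ at $\mu^y(\phi)$. With $\delta=|\pi(\phi)-\mu^y(\phi)|$, we have $-\varepsilon_0\delta^2/2\leqslant B^y\leqslant C\delta^2$. Under the product measure, $\mathbb P(\delta\geqslant t)\leqslant2\exp(-Nt^2/(8\|\phi\|_\infty^2))$ by Hoeffding's inequality in Hilbert spaces \cite{Pin}. So, uniformly in $y$ and $N$,
\begin{equation}\label{eq:rough}
\E e^{-NB^y}\geqslant c\,,\qquad\E e^{-2NB^y}\leqslant C\,.
\end{equation}
By Cauchy--Schwarz, for every event $\Omega$,
\begin{equation}\label{eq:loc}
\m\big(\Omega\cap\{|u-y|\leqslant\rho\}\big)\leqslant Ce^{-NG(y)+N\rho^2/2}\,(\nu^y)^{\otimes N}(\Omega)^{1/2}\,.
\end{equation}
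Summing over a $\rho$-net and letting $\rho\to0$, we get for every closed $\mathcal K\subset\R^r$
\begin{equation}\label{eq:ld}
\m(u\in\mathcal K)\leqslant\exp\big(-N\inf_{\mathcal K}G+o(N)\big)\,.
\end{equation}

\subsection{The two key estimates}

\begin{prop}\label{prop:gap}
There is $c>0$ such that, for $N$ large, the $(n+1)$-th min-max value of $-\cL_o$ on $L^2(\mu_\infty^N)$ is at least $c$.
\end{prop}

To state the second estimate we need a basis of $\R^\cM$. Order $\cM$ by increasing free energy, breaking ties arbitrarily. For $a\in\cM$, let $\sigma_a$ be the largest level such that the component $E_a$ of $\{G<\sigma_a\}$ containing $y_a$ contains no earlier minimum. For the first element, $\sigma_a=\infty$ and $E_a=\R^r$. Let $\mathbf 1_a$ be the indicator of $\{b\in\cM:y_b\in E_a\}$. These functions form a triangular basis.

\begin{lem}\label{lem:basis}
For $g=\sum_a\alpha_a\mathbf 1_a$, with constants independent of $g$ and $N$,
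\[|g|_N^2\asymp\sum_a\alpha_a^2e^{-N\cF_a}\,,\qquad\cD(g)\asymp\sum_a\alpha_a^2e^{-N\sigma_a}\,.\]
In particular $\cD(g)\leqslant Ce^{-cN}|g|_N^2$.
\end{lem}

\begin{proof}
The upper bounds hold because $a$ is lowest in $E_a$, and because $\mathbf 1_a(s^+)=\mathbf 1_a(s^-)$ when $\cF_s<\sigma_a$. By triangularity, $\alpha_a$ is a fixed linear combination of values $g(b)$ with $\cF_b\leqslant\cF_a$. This gives the first lower bound.

For the second, suppose $\sigma_a<\infty$. Call two minima equivalent if they are equal or connected in $\{G\leqslant\sigma_a\}$. By induction on the critical levels, the classes are the components of the graph with edges $\{s^-,s^+\}$, $\cF_s\leqslant\sigma_a$. We have $\sigma_b>\sigma_a$ exactly when $b$ is first in its class. The corresponding $\mathbf 1_b$ are constant on classes, so by counting dimensions they span all the functions that are constant on classes. The linear form $\alpha_a$ therefore vanishes on those functions. Hence it is a fixed combination of the differences $g(s^+)-g(s^-)$ with $\cF_s\leqslant\sigma_a$.
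\end{proof}

Fix a small $\rho_0>0$. Set $\mathcal O_a=\{|u-y_a|\leqslant\rho_0\}$, and let $\iota g$ be the function equal to $g(a)$ on $\mathcal O_a$ for each $a\in\cM$, and to $0$ elsewhere.

\begin{prop}\label{prop:trial}
We have $\m(\mathcal O_a)\sim p_a$. There are smooth functions $f_a\in D(\cL)$, depending on $N$ and with values in $[0,1]$, such that the linear map $J$ defined by $J\mathbf 1_a=f_a$ satisfies, uniformly in $g$,
\[\|Jg-\iota g\|=o(|g|_N)\,,\qquad\cE(Jg)=(1+o(1))\cD(g)\,,\qquad\|\cL Jg\|^2=o(\cD(g))\,.\]
Moreover, for every $\eta>0$ and $N$ large, $f_a=1_{E_a}(u)$ on $\{G(u)\leqslant\sigma_a-\eta\}$.
\end{prop}

\subsection{Proof of Theorem~\ref{thm:spec}}

\emph{Step 1: separation of the spectrum.} Apply Proposition~\ref{prop:trial} to the overdamped process. With Proposition~\ref{prop:gap}, it shows that $-\cL_o$ has $n$ exponentially small eigenvalues and that the rest of its spectrum lies in $[c,\infty)$. Let $\Pi_o$ be the orthogonal projection onto the first $n$ eigenfunctions. In the overdamped case, take $\Pi=\Pi_o$.

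In the kinetic case, let $P_v$ be the average over velocities and, following \cite{DMS}, set $\mathcal B=(1-\cL_o)^{-1}(TP_v)^*$. We have $P_vTP_v=0$, $(TP_v)^*TP_v=-\cL_oP_v$ and $STP_v=-TP_v$. It follows that
\[\mathcal B=P_v\mathcal B(I-P_v),\quad\|\mathcal B\|\leqslant\tfrac12,\quad\|T\mathcal B\|\leqslant1,\quad\mathcal BS=-\mathcal B,\quad\mathcal BTP_v\geqslant c(P_v-\Pi_o).\]
For a function $g$ of the positions, $(I-P_v)T^2g=\bv\cdot\na^2g\,\bv-\Delta g$. Since $\na^2U_N\geqslant-C$, Bochner's formula gives
\[\|(I-P_v)T^2g\|^2=2\|\na^2g\|^2\leqslant2\|\cL_og\|^2+C\|\na g\|^2\,.\]
By duality, $\|\mathcal BT(I-P_v)\|\leqslant C$.

Consider the equivalent scalar product $\langle f,g\rangle_\delta=\langle f,g\rangle-\delta\langle(\mathcal B+\mathcal B^*)f,g\rangle$, and write $f^\perp=f-P_vf$. For $\delta>0$ small and independent of $N$,
\begin{align}
\operatorname{Re}\langle\cL f,f\rangle_\delta&\leqslant-\gamma\|f^\perp\|^2-c\delta\big(\|P_vf\|^2-\|\Pi_of\|^2\big)+C\delta\|f^\perp\|\|f\|\nonumber\\
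&\leqslant-c'\|f\|^2+\|\Pi_of\|^2\,.\label{eq:hypo}
\end{align}

If $g$ is in the range of $\Pi_o$, then $\cL g=-\cL^*g=\bv\cdot\na g$ has norm $o(\|g\|)$. So $\cL'=(I-\Pi_o)\cL(I-\Pi_o)$ differs from $\cL$ by a bounded operator of norm $o(1)$. The operator $\cL'$ vanishes on the range of $\Pi_o$. On the kernel of $\Pi_o$, \eqref{eq:hypo} shows that its semigroup is bounded by $Ce^{-ct}$. Its resolvent is thus uniformly bounded on a small fixed circle around $0$.

By a Neumann series, the Riesz projection $\Pi$ of $\cL$ for this circle is defined and satisfies $\|\Pi-\Pi_o\|=o(1)$. It therefore has rank $n$. On the invariant subspace $\ker\Pi$ we have $\|\Pi_of\|=o(\|f\|)$, so \eqref{eq:hypo} yields $\|e^{t\cL}(I-\Pi)\|\leqslant Ce^{-ct}$. In particular, for both processes,
\begin{equation}\label{eq:w}
w=f-\Pi f\quad\Longrightarrow\quad\|w\|+\|\cL w\|\leqslant C\|\cL f\|\,.
\end{equation}

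\emph{Step 2: the small eigenvalues.} Let $\cR f(\bx,\bv)=f(\bx,-\bv)$, with $\cR=I$ in the overdamped case. Since $\cL^*=\cR\cL\cR$, both $\cL$ and $\Pi$ are symmetric for the form $(f,g)_\cR=\langle f,\cR g\rangle$. The Gaussian Poincaré inequality in the velocities gives
\[\|f-\cR f\|^2\leqslant C\,\cE(f)\,.\]
Take $f=Jg$ with $g$ real, and $w=f-\Pi f$. Then
\[-(\cL\Pi f,\Pi f)_\cR=\cE(f)+\langle\cL f,f-\cR f\rangle+(\cL w,w)_\cR\,.\]
By \eqref{eq:w} and Proposition~\ref{prop:trial}, the last two terms are $o(\cD(g))$, and
\begin{equation}\label{eq:close}
\|\Pi Jg-\iota g\|=o(|g|_N)\,.
\end{equation}
As $\cR\iota g=\iota g$, we obtain, uniformly in $g$,
\begin{equation}\label{eq:forms}
(\Pi Jg,\Pi Jg)_\cR=(1+o(1))|g|_N^2\,,\qquad-(\cL\Pi Jg,\Pi Jg)_\cR=(1+o(1))\cD(g)\,.
\end{equation}
Hence $\Pi J$ is a bijection onto the range of $\Pi$. On that space $(\cdot,\cdot)_\cR$ is a scalar product, uniformly equivalent to $\langle\cdot,\cdot\rangle$, for which $\cL$ is self-adjoint. The $n$ eigenvalues are therefore real, and the min-max principle with \eqref{eq:forms} gives $\lambda_j=(1+o(1))\lambda_j^Q$. The bounds on $e^{t\cL}-\nu_\infty^N$ follow by diagonalizing $\cL$ on this space. \qed

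\subsection{Proofs of Theorem~\ref{thm:time} and Corollary~\ref{cor:risk}}

\emph{Step 1: preliminary bounds.} At a critical point $\mu$, as in \eqref{eq:tilt},
\begin{equation}\label{eq:crit}
\m=e^{-N\cF(\mu)}e^{-NB}\nu^{\otimes N}\,,
\end{equation}
where $B$ is the remainder of the first-order Taylor expansion of $\hat\Phi(\pi(\hat\phi))$ at $\mu(\hat\phi)$. Condition $\nu_a^{\otimes N}$ on $\{\sqrt N|\pi(\hat\phi)-\mu_a(\hat\phi)|\leqslant R\}$. This changes probabilities by $O(R^{-2})$, so it suffices to treat the conditioned law for each large fixed $R$. Then $\bZ_0\in\mathcal O_a$ for $N$ large. By \eqref{eq:crit} and the invariance of $\m$,
\begin{equation}\label{eq:dens}
\mathrm{Law}(\bZ_t)\leqslant C\m/p_a\qquad\text{for all }t\geqslant0\,.
\end{equation}

Let $\mathcal K=\{G\leqslant\cF_a\}\setminus\{y_a\}$, which is compact. The maps $\mu\mapsto\mu(\theta)$ and $y\mapsto\mu^y$ send $\mathcal T_a$ to $\mathcal K$ and $\mathcal K$ to $\mathcal T_a$. For $y\in\mathcal K$, the event $\{\mathcal W_1(\pi_\bx,\mu^y)>\varepsilon\}$ has exponentially small probability under $(\mu^y)^{\otimes N}$, by Gaussian concentration. Apply \eqref{eq:loc} on a finite cover of $\mathcal K$ by small balls, and \eqref{eq:ld} outside them. This shows that $\{\mathcal W_1(\pi_\bx,\mathcal T_a)>\varepsilon\}\setminus\mathcal O_a$ has mass $o(p_a)$. Hence
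\begin{equation}\label{eq:stay}
\sup_{t\geqslant0}\mathbb P(t<\tau,\ \bZ_t\notin\mathcal O_a)\longrightarrow0\,.
\end{equation}

Let $\beta\in(0,1]$ and $w\in\mathcal C_c^\infty$. Itô's formula for $w^2$, with \eqref{eq:dens} and $\cE(w)\leqslant\|w\|\|\cL w\|$, gives
\begin{equation}\label{eq:max}
\E\big[e^{-\beta\tau}w^2(\bZ_\tau)\big]\leqslant\frac C{\beta p_a}\big(\|w\|^2+\|\cL w\|^2\big)\,.
\end{equation}
The same holds for every stopping time. Convergence in graph norm thus implies locally uniform convergence along trajectories, in probability. So \eqref{eq:max} and Dynkin's formula extend to all continuous $w\in D(\cL)$.

\emph{Step 2: a resolvent equation.} Let $h:\cM\to[0,1]$ be the minimizer in the definition of $k_a$. Then $|h|_N^2=O(p_a)$, so $k_a\to0$ by Lemma~\ref{lem:basis}. Fix $\zeta>0$ and set $\beta=\zeta k_a$ and $g=(\beta-Q)h$.

We have $Qh(a)=-k_a$, and $Qh=0$ outside $\cM_a\cup\{a\}$. On $\cM_a$ we have $Qh\geqslant0$ and $\sum_{b\in\cM_a}p_bQh(b)=p_ak_a$. Therefore
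\[g(a)=\beta+k_a\,,\qquad\max|g|=O(\beta)\,,\qquad|g|_N^2=O(\beta^2p_a)\,.\]
Define $f=(\beta-\cL)^{-1}\Pi Jg$ and write $f=\Pi Jh'$. This function is a finite sum of eigenfunctions, hence smooth by hypoellipticity.

Let $\cD_\beta=\beta|\cdot|_N^2+\cD$. Test the equation for $f$ against $\Pi Jg'$ in the form $(\cdot,\cdot)_\cR$. The polarized version of \eqref{eq:forms} gives
\[\cD_\beta(h'-h,g')=o(1)\Big(\sqrt{\cD_\beta(h')}+\sqrt{\beta p_a}\Big)\sqrt{\cD_\beta(g')}\,.\]
Take $g'=h'-h$. Since $\cD_\beta(h)=O(\beta p_a)$, we get $\cD_\beta(h'-h)=o(\beta p_a)$. In particular,
\[h'(a)\to1\,,\qquad h'\to0\text{ on }\cM_a\,,\qquad|h'|_N^2=O(p_a)\,,\qquad\cD(h')=O(\beta p_a)\,.\]

\emph{Step 3: conclusion.} Dynkin's formula reads
\[\E f(\bZ_0)=\E\int_0^\tau e^{-\beta t}\,\Pi Jg(\bZ_t)\,\dd t+\E\big[e^{-\beta\tau}f(\bZ_\tau)\big]\,.\]
By \eqref{eq:close} and \eqref{eq:dens}, the left side tends to $1$. Using also \eqref{eq:stay}, the first term on the right is $(1+1/\zeta)(1-\E e^{-\beta\tau})+o(1)$.

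In the last term, $f$ may be replaced by $Jh'$, by \eqref{eq:max}, \eqref{eq:w} and $\|\cL Jh'\|^2=o(\beta p_a)$. At time $\tau$, the vector $u$ is within $C\varepsilon$ of a component of $\mathcal K$, and this component contains some $y_b$ with $b\in\cM_a$. Write $h'=\sum_j\alpha_j\mathbf 1_j$.
\begin{itemize}
\item If $\sigma_j>\cF_a$, then $f_j(\bZ_\tau)=\mathbf 1_j(b)$ for $\varepsilon$ small, by the last statement of Proposition~\ref{prop:trial}.
\item If $\sigma_j\leqslant\cF_a$, then $\cF_j<\cF_a$, and $\alpha_j\to0$ by Lemma~\ref{lem:basis}.
\end{itemize}
So $Jh'(\bZ_\tau)=h'(b)+o(1)=o(1)$, uniformly. We conclude that $\E e^{-\zeta k_a\tau}\to1/(1+\zeta)$, which proves Theorem~\ref{thm:time}.

For the corollary, let $f$ now be a bounded function on $\X$ and $\eta>0$. By \eqref{eq:loc} and \eqref{eq:ld}, the event $\mathcal O_a\cap\{|\pi(f)-\mu_a(f)|>\eta\}$ has mass $o(p_a)$. It remains to use \eqref{eq:dens}, \eqref{eq:stay} and $\mathbb P(\tau>t/k_a)\to e^{-t}$. \qed

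\section{Uniform gap and trial functions}\label{sec:key}

\subsection{Proof of Proposition~\ref{prop:gap}}\label{sec:gap}

Let $\mu^{N,y}=Z_y^{-1}e^{-U_N^y}\dd\bx$, where $U_N^y=U_N+N|u-y|^2/2$. By \eqref{eq:tilt} and \eqref{eq:rough}, $Z_y\asymp e^{-NG(y)}$ uniformly in $y$ and $N$. Set $R=\sqrt\Lambda\|\phi\|_\infty+1$.

\emph{Step 1: a uniform Poincaré inequality for $|y_2|\leqslant R$.} Under $\mu^{N,y}$, the conditional potential of $x_i$ given the other particles is the sum of a strongly convex function and a function of bounded oscillation. The bounds depend only on $V,\Phi,\phi,\Lambda$, and in particular not on $\varepsilon_0$ or $P$. By the Bakry--Émery and Holley--Stroock criteria, the conditional law has a spectral gap at least $c_1>0$, with the same dependence.

Write Bochner's formula for the reversible generator $\cL^y$ of $\mu^{N,y}$. Discard the off-diagonal blocks of $\na^2f$, and apply the conditional gap in each variable, in its integrated Bochner form. For $f\in\mathcal C_c^\infty$ this gives
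\[\int(\cL^yf)^2\dd\mu^{N,y}\geqslant\int\Big(c_1|\na f|^2+\sum_{i\neq j}\na_if\cdot\na_{ij}^2U_N^y\,\na_jf\Big)\dd\mu^{N,y}\,.\]
With $\xi_i=\na\phi(x_i)\cdot\na_if\in\mathbb H$, the sum equals
\[\frac1N\na^2\Phi_c\Big[\sum_i\xi_i,\sum_i\xi_i\Big]-\frac1N\sum_i\na^2\Phi_c[\xi_i,\xi_i]\geqslant-\Big(\varepsilon_0\|\na\phi\|_\infty^2+\frac CN\Big)|\na f|^2\,.\]
We require $\varepsilon_0\|\na\phi\|_\infty^2\leqslant c_1/4$. Then $\mu^{N,y}$ has a spectral gap at least $c_1/2$ for $N$ large.

\emph{Step 2: a mixture.} Let $\bar y$ be the projection of $y$ on the convex set $\{|y_2|\leqslant R\}$. This set contains the unit ball around every value of $u$. Hence $|y-u|^2\geqslant|\bar y-u|^2+|y-\bar y|^2$, and $Z_y\leqslant e^{-N|y-\bar y|^2/2}Z_{\bar y}$. The density of $Z_y\mu^{N,\bar y}$ is therefore at most $e^{-U_N-N|y-u|^2/4}$. It equals $e^{-U_N-N|y-u|^2/2}$ when $|y-u|\leqslant1$. Integrating in $y$,
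\begin{equation}\label{eq:mix}
\int_{\R^r}\mu^{N,\bar y}\,e^{-NG(y)}\dd y\asymp N^{-r/2}e^{-U_N}\dd\bx\,.
\end{equation}

\emph{Step 3: the auxiliary variable.} The Dirichlet form of $e^{-NG}\dd y$ is unitarily equivalent to that of
\[-\Delta+\frac{N^2}4|\na G|^2-\frac N2\Delta G\quad\text{on }L^2(\R^r)\,.\]
Here $|\na G|^2$ has finitely many zeros, all non-degenerate, and stays away from $0$ at infinity, while $-\Delta G$ is bounded below. Under these conditions, the harmonic approximation theorem \cite[Theorem 1.1]{Sim} states that the min-max values, divided by $N$, converge to the eigenvalues of the direct sum of the harmonic oscillators attached to the zeros. Exactly $n$ of these limits vanish, one for each local minimum of $G$. Thus, under $n$ linear constraints on $g$,
\begin{equation}\label{eq:witten}
\int g^2e^{-NG}\leqslant\frac CN\int|\na g|^2e^{-NG}\,.
\end{equation}

Let $f\in\mathcal C_c^\infty(\X^N)$ and $g(y)=\mu^{N,\bar y}(f)$. By Step 1, each coordinate of $u$ has variance $O(1/N)$ under $\mu^{N,\bar y}$. So, almost everywhere,
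\[|\na g(y)|^2\leqslant N^2\big|\mathrm{Cov}_{\mu^{N,\bar y}}(f,u)\big|^2\leqslant CN\Var_{\mu^{N,\bar y}}(f)\,.\]
Now write $\mu^{N,\bar y}(f^2)=\Var_{\mu^{N,\bar y}}(f)+g^2(y)$ and integrate against $e^{-NG}$. By \eqref{eq:witten}, Step 1 and \eqref{eq:mix}, we get $\mu_\infty^N(f^2)\leqslant C\mu_\infty^N(|\na f|^2)$ under $n$ linear constraints on $f$. \qed

\subsection{The unstable mode}

Fix $s\in\cS$ and write $A=I+K$, $L$ and $\nu$ for $A_s$, $L_s$ and $\nu_s$. On $L^2_0(\nu)$, define
\[[\psi,\psi']=-\nu(\psi'A^{-1}\psi)\,.\]
This form is Lorentzian: it is negative definite on the $[\cdot,\cdot]$-orthogonal complement of any $\psi$ with $[\psi,\psi]>0$.

\begin{proof}[Proof of Lemma~\ref{lem:omega}]
Let $R_\omega=(\omega-L)^{-1}$ on $L^2_0(\nu)$, and consider the equation
\begin{equation}\label{eq:disp}
\det\big(I+(I-\omega R_\omega)K\big)=0\,.
\end{equation}
The operator $\omega R_\omega$ tends strongly to $0$ as $\omega\to0$, by ergodicity, and to $I$ as $\omega\to\infty$. Since $K$ is of trace class, the determinant goes continuously from $\det A<0$ to $1$. So there is a root $\omega>0$, and a real $\xi\neq0$ with $\xi=LR_\omega K\xi$. Then $\psi=R_\omega K\xi$ satisfies $L\psi=\xi$ and $AL\psi=\omega\psi$.

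Suppose that $\psi_1,\psi_2$ are independent eigenfunctions with eigenvalues $\omega_1,\omega_2>0$. Along $\psi(t)=\alpha_1e^{\omega_1t}\psi_1+\alpha_2e^{\omega_2t}\psi_2$ we have $\frac{\dd}{\dd t}[\psi(t),\psi(t)]=2\nu(\Gamma\psi(t))\geqslant0$. Integrating from $-\infty$ shows that $[\cdot,\cdot]$ is non-negative on a plane, which is impossible.
\end{proof}

The eigenfunction satisfies $\nu(\Gamma\psi_s)=\omega_s[\psi_s,\psi_s]$, and this quantity is positive. This is clear in the overdamped case. In the kinetic case, suppose that $\na_v\psi_s=0$. Then $L\psi_s=v\cdot\na_x\psi_s$ is odd in $v$ and equals $\omega_sA^{-1}\psi_s$, which does not depend on $v$. This forces $\psi_s=0$, a contradiction. We may thus normalize $\psi_s$ so that
\begin{equation}\label{eq:norm}
[\psi_s,\psi_s]=1\,,\qquad\nu(\Gamma\psi_s)=\omega_s\,,\qquad\det(A+2\psi_s\otimes\psi_s)=|\det A|\,.
\end{equation}
The last identity is the formula for the determinant of a rank-one perturbation.

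\begin{lem}\label{lem:lorentz}
If $[\psi,\psi]>0$ and $[\psi',\psi']>0$, then $b=[\psi,\psi']\neq0$, and the quadratic form $h\mapsto\nu(hAh)+\frac2b\,\nu(h\psi)\,\nu(h\psi')$ is positive definite.
\end{lem}

\begin{proof}
The Lorentzian property gives $b\neq0$. After rescaling, assume that $[\psi,\psi]=[\psi',\psi']=1$ and $b>0$. The vectors $\psi_\pm=(\psi\pm\psi')/2$ are orthogonal, with $[\psi_\pm,\psi_\pm]=(1\pm b)/2$. So $b>1$ unless $\psi_-=0$. Let $t_\pm=\nu(h\psi_\pm)$, and let $\xi$ be the component of $Ah$ orthogonal to $\psi_\pm$ for $[\cdot,\cdot]$. The form equals
\[\Big(\frac2b-\frac2{b+1}\Big)t_+^2+\Big(\frac2{b-1}-\frac2b\Big)t_-^2-[\xi,\xi]\,,\]
where the middle term is absent if $\psi_-=0$.
\end{proof}

We also need the following local version of the Laplace method of \cite{Bol}. It is proved in Appendix~\ref{app}.

\begin{lem}\label{lem:laplace}
Let $\mu$ be any critical point and $\psi\in L^2_0(\nu)$ a bounded function. Set $\Psi=(\hat\phi-\mu(\hat\phi),\psi)$ and $M=\pi(\Psi)$. Let $\q$ be a bounded quadratic form such that the self-adjoint operator $A_\q$ defined by $\nu(hA_\q h)=\nu(hAh)+2\q(\nu(h\Psi))$ is positive definite. Then, for all $\epsilon>0$ small enough:
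\begin{enumerate}
\item[(i)] $\displaystyle\int_{|M|\leqslant\epsilon}e^{-N\q(M)+cN|M|^2}\dd\m\leqslant Ce^{-N\cF(\mu)}$ for some $c,C>0$.
\item[(ii)] Let $\alpha\in\R$ and $g\in L^2_0(\nu)$. Suppose that, under $\nu^{\otimes N}$, the variables $X_N$ are bounded in every $L^p$ with $p<\infty$, and $X_N-\alpha-N\pi(g)^2\to0$ in probability. Then
\[e^{N\cF(\mu)}\int_{|M|\leqslant\epsilon}X_Ne^{-N\q(M)}\dd\m\longrightarrow\frac{\alpha+\nu(gA_\q^{-1}g)}{\sqrt{\det A_\q}}\,.\]
\end{enumerate}
\end{lem}

\subsection{Proof of Proposition~\ref{prop:trial}}

At a minimizer, apply Lemma~\ref{lem:laplace} with $\psi=0$ and $\q=0$. By \eqref{eq:loc} and \eqref{eq:ld}, the part of $\mathcal O_a$ where $|M|>\epsilon$ has mass $o(p_a)$. Hence $\m(\mathcal O_a)\sim p_a$.

For the first element of $\cM$, set $f_a=1$. We construct the other $f_a$ for a fixed small $\delta>0$, which is sent to $0$ at the end. The constants in $O(\delta)$ do not depend on $\delta$, while the other constants may.

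\emph{Step 1: the profile near a saddle.} Fix $s\in\cS$. Let $e_s$ be the unit eigenvector of $\na^2G(y_s)$ with negative eigenvalue that points to the valley of $s^+$, and let $\psi'=\Theta e_s$. By \eqref{eq:wood}, $[\psi',\psi']>0$. Choose the sign of $\psi_s$ so that $[\psi_s,\psi']>0$. Pick a centered $\psi\in\mathcal C_c^\infty+\R$ within distance $\delta$ of $\psi_s$ in the graph norm of $L$, and set
\[\ell_s=\pi(\psi)\,,\qquad\ell_s'=\pi(\psi')=e_s\cdot(u-y_s)\,.\]
Let $M_s$ be the vector $M$ of Lemma~\ref{lem:laplace} for $\mu_s$ and $\psi$. Both $\ell_s$ and $u-y_s$ are bounded linear functions of $M_s$. By Lemma~\ref{lem:lorentz} and continuity in $\psi$, we can apply Lemma~\ref{lem:laplace} with each of the forms
\[\q=\ell_s^2\qquad\text{and}\qquad\q=\ell_s\ell_s'/[\psi,\psi']\,.\]
Fix $\epsilon$ suitable for both, and for all $s$. Under $\nu^{\otimes N}$, the event $\{|M_s|>\epsilon\}$ has exponentially small probability. By \eqref{eq:loc}, for $\rho\in(0,\delta)$ small enough,
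\begin{equation}\label{eq:far}
\m(|u-y_s|\leqslant2\rho,\ |M_s|>\epsilon)\leqslant Ce^{-N(\cF_s+c)}\,.
\end{equation}

Let $\Xi$ be the standard Gaussian distribution function and $\varphi_s=\Xi(\sqrt N\ell_s)$. By the chain rule,
\[\Gamma\varphi_s=\frac{e^{-N\ell_s^2}}{2\pi}\,\pi(\Gamma\psi)\,,\qquad(\cL\varphi_s)^2=\frac{e^{-N\ell_s^2}}{2\pi}\,N\big(\cL\ell_s-\ell_s\,\pi(\Gamma\psi)\big)^2\,.\]
Write $\partial=\na_v$ in the kinetic case and $\partial=\na_x$ in the overdamped case. Then
\[\cL\ell_s=\pi(L\psi)-\big(\na\hat\Phi(\pi(\hat\phi))-\na\hat\Phi(\mu_s(\hat\phi))\big)\cdot\pi(\na\hat\phi\cdot\partial\psi)\,.\]
In both cases, integration by parts gives $\nu(\na\hat\phi\cdot\partial\psi)=-\nu(\hat\phi L\psi)$. Hence, under $\nu^{\otimes N}$,
\[\sqrt N\big(\cL\ell_s-\ell_s\,\pi(\Gamma\psi)\big)-\sqrt N\,\pi(g)\longrightarrow0\,,\qquad g=AL\psi-\nu(\Gamma\psi)\psi\,,\]
in probability, and both terms are bounded in every $L^p$. By the eigenvalue equation and \eqref{eq:norm}, $\|g\|_{L^2(\nu)}=O(\delta)$.

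Let $\Omega_s=\{|u-y_s|<\rho,\ |M_s|\leqslant\epsilon\}$. Lemma~\ref{lem:laplace}(ii) with $\q=\ell_s^2$, together with \eqref{eq:norm}, yields
\begin{equation}\label{eq:saddle}
\lim_{N\to\infty}\frac1{\cc_s}\int_{\Omega_s}\Gamma\varphi_s\,\dd\m=1+O(\delta)\,,\qquad\lim_{N\to\infty}\frac1{\cc_s}\int_{\Omega_s}(\cL\varphi_s)^2\dd\m=O(\delta^2)\,.
\end{equation}

\emph{Step 2: gluing.} Fix $a$ with $\sigma=\sigma_a<\infty$. Let $\cS_a$ be the set of separating saddles of level $\sigma$ adjacent to $E_a$. Remove from $\{G\leqslant\sigma\}$ the open balls $B(y_s,\rho)$, $s\in\cS_a$. What remains is the disjoint union of a compact set $\mathcal K_1\subset\bar E_a$ and a compact set $\mathcal K_0$ disjoint from $\bar E_a$.

Take cutoffs $\chi,\chi_s\in\mathcal C_c^\infty(\R^r,[0,1])$, with $\chi=1$ near $\mathcal K_1$ and $\chi=0$ near $\mathcal K_0$, and with $\chi_s$ equal to $1$ on $B(y_s,\rho)$ and supported in $B(y_s,2\rho)$. Set
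\[f_a=\chi(u)+\sum_{s\in\cS_a}\chi_s(u)\Big(\Xi(\pm\sqrt N\ell_s)-\chi(u)\Big)\,,\]
where the sign is $+$ if $\mathbf 1_a(s^+)=1$ and $-$ otherwise. Then $f_a=1_{E_a}(u)$ on $\{G(u)\leqslant\sigma-O(\delta)\}$. We claim that
\begin{equation}\label{eq:out}
\int_{(\bigcup_{s\in\cS_a}\Omega_s)^c}\big(\Gamma f_a+(\cL f_a)^2\big)\dd\m=o(e^{-N\sigma})\,.
\end{equation}

The integrand is bounded everywhere by $CN^CY$, with $Y=\pi(1+|z|^C)$. Since $U_N\geqslant\sum_iV(x_i)-CN$, we have $\int Y^p\dd\m\leqslant C_pe^{CN}$ with $C$ independent of $p$. In particular $f_a\in D(\cL)$. Call a function with values in $[0,1]$, or an event, \emph{negligible} if its mass is $O(e^{-N(\sigma+c)})$ for some $c>0$. By Hölder's inequality with $p$ large, the product of $N^CY$ and a negligible function has integral $o(e^{-N\sigma})$.

For any $\eta>0$, the event $\{G(u)\geqslant\sigma+\eta\}$ is negligible by \eqref{eq:ld}. So are the events in \eqref{eq:far}. Discard them, with $\eta$ small. At the remaining points of the domain of integration, $\chi$ is locally constant. Only the annuli $\rho\leqslant|u-y_s|\leqslant2\rho$ can then contribute. On such an annulus we have $c\rho\leqslant|M_s|\leqslant\epsilon$, and $\chi(u)$ is the indicator of $\{\pm\ell_s'>0\}$ by the Morse lemma. There are two cases.
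\begin{itemize}
\item The part where $\ell_s\ell_s'\leqslant0$ is negligible, by Lemma~\ref{lem:laplace}(i) with $\q=\ell_s\ell_s'/[\psi,\psi']$.
\item Where $\ell_s\ell_s'>0$, we have $|\Xi(\pm\sqrt N\ell_s)-\chi(u)|\leqslant e^{-N\ell_s^2/2}$. The integrand is then at most $CN^CYe^{-N\ell_s^2}$. The restriction of $e^{-N\ell_s^2}$ to $\{c\rho\leqslant|M_s|\leqslant\epsilon\}$ is negligible, by Lemma~\ref{lem:laplace}(i) with $\q=\ell_s^2$.
\end{itemize}
This proves \eqref{eq:out}.

\emph{Step 3: conclusion.} On $\Omega_s$, $s\in\cS_a$, the function $f_a$ equals $\varphi_s$ or $1-\varphi_s$, according to the sign of $\mathbf 1_a(s^+)-\mathbf 1_a(s^-)$. Any other saddle for which this difference is non-zero has level larger than $\sigma_a$. So \eqref{eq:saddle}, \eqref{eq:out} and Cauchy--Schwarz give
\begin{align*}
\cE(f_a,f_b)&=\cD(\mathbf 1_a,\mathbf 1_b)+(O(\delta)+o(1))\,e^{-N(\sigma_a+\sigma_b)/2}\,,\\
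\|\cL f_a\|^2&=(O(\delta^2)+o(1))\,e^{-N\sigma_a}\,.
\end{align*}
Next, $\cF_a$ is the minimum of $G$ on $E_a$. The bounded function $f_a-\iota\mathbf 1_a$ therefore vanishes on $\{G(u)<\cF_a+\eta\}$ for $\eta$ small. By \eqref{eq:ld}, its squared norm is $o(p_a)$.

Finally, let $\delta=\delta_N$ tend to $0$ slowly enough. By Lemma~\ref{lem:basis}, the estimates on basis vectors extend uniformly to all $g$. \qed

\appendix
\section{Proof of auxiliary lemma}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:laplace}]
Expectations are taken under $\nu^{\otimes N}$, and $B$ is as in \eqref{eq:crit}. The main point is that, for some $p>1$ and $c,\epsilon>0$,
\begin{equation}\label{eq:ui}
\sup_N\E\Big[e^{-pN(B+\q(M)-c|M|^2)}1_{|M|\leqslant\epsilon}\Big]<\infty\,.
\end{equation}

Let $\Sigma$ be the covariance operator of $\Psi$. Since $A_\q-I$ is compact, $A_\q$ is coercive. For $p-1$, $c$ and $\epsilon$ small, Taylor's formula therefore bounds the exponent in \eqref{eq:ui} by $N\mathcal Q(M)/2$, where $\mathcal Q$ is a bounded quadratic form with $\Sigma^{1/2}\mathcal Q\Sigma^{1/2}\leqslant\vartheta$ for some $\vartheta\in(0,1)$.

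Decompose $M=M'+M''$, where $M'$ is the projection on the finitely many eigenvectors of $\Sigma$ with eigenvalue above a positive threshold. Decompose $\Psi=\Psi'+\Psi''$ in the same way. By Young's inequality, there are $\vartheta'<1$ and $C'$, independent of the threshold, such that
\[\mathcal Q(M)\leqslant\vartheta'|\Sigma^{-1/2}M'|^2+C'|M''|^2\,.\]
The vector $\Psi$ has all exponential moments. For any $\eta>0$, Chernoff's bound on a finite net of the unit sphere gives, for all $N$ and all small $t$,
\[\mathbb P(|\Sigma^{-1/2}M'|\geqslant t)\leqslant Ce^{-(1-\eta)Nt^2/2}\,.\]
For the other part, Pinelis' inequality \cite[Theorem 3.1]{Pin} states that, for $\lambda>0$,
\[\mathbb P(|M''|\geqslant t)\leqslant2\exp\Big(-N\lambda t+N\nu\big(e^{\lambda|\Psi''|}-1-\lambda|\Psi''|\big)\Big)\,.\]
For any $\varsigma>\nu(|\Psi''|^2)$, the choice $\lambda=t/(2\varsigma)$ bounds this by $2e^{-Nt^2/(4\varsigma)}$ for all small $t$.

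Choose conjugate exponents $p_1,p_2$ and $\eta>0$ with $p_1\vartheta'<1-\eta$. Next, take the threshold so low that $\varsigma$ can be chosen with $2p_2C'\varsigma<1$. Finally, take $\epsilon$ so small that both tail bounds hold on the range allowed by $|M|\leqslant\epsilon$. Hölder's inequality then gives \eqref{eq:ui}.

Statement (i) follows from \eqref{eq:ui} and \eqref{eq:crit}. For (ii), \eqref{eq:ui} shows that the variables $X_Ne^{-N(B+\q(M))}1_{|M|\leqslant\epsilon}$ are uniformly integrable. Let $(\kappa_j,h_j)$ be the eigenvalues and orthonormal eigenfunctions of the trace class operator $A_\q-I$, and let $\xi$ be the isonormal Gaussian process on $L^2_0(\nu)$. By the central limit theorem in Hilbert spaces, these variables converge in law to
\[\big(\alpha+\xi(g)^2\big)\exp\Big(-\frac12\sum_j\kappa_j\,\xi(h_j)^2\Big)\,.\]
The expectation of this limit is $(\alpha+\nu(gA_\q^{-1}g))/\sqrt{\det A_\q}$.
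\end{proof}

\end{document}
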